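\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\newcommand{\rr}{\mathbb R}
\newcommand{\an}{\mathrm{an}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}

\title{Torsion and fibrations with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

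\begin{document}
\maketitle

\begin{abstract}
We extend the fibration formula for analytic torsion of L\"uck, Schick and Thielmann to all smooth bundles $F\to E\xrightarrow{f}B$ of compact manifolds with corners. Nothing is assumed about orientations, dimensions, the flat bundle $V$, or the Riemannian metrics on $E$, $B$ and $V$. The Pfaffian of $B$ is replaced by its Gauss--Bonnet measure, and two local terms appear. One is a Chern--Simons term which vanishes for unimodular metrics on $V$. The other is the rank of $V$ times a curvature integral over the boundary faces. On the way we show that analytic torsion is defined on every compact Riemannian manifold with corners, and we prove the Cheeger--M\"uller theorem for these manifolds.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

In this paper a \emph{manifold} $M$ is a compact smooth manifold with corners, locally modelled on $\rr^m\times[0,\infty)^k$. It need not be orientable and its faces need not be embedded. Let $V$ be a flat real vector bundle of rank $r$ over $M$. Fix Riemannian metrics $g$ on $M$ and $h$ on $V$, smooth up to the boundary. The maximal closed extension of $d$ on square integrable $V$-valued forms defines Laplace operators $\Delta^q$; this is the absolute boundary condition. We will see that their zeta functions $\zeta_q$ are holomorphic at zero, so that we can form the analytic torsion
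\begin{equation}\label{def}
\rho_\an(M;V):=\frac12\sum_q(-1)^q\, q\,\zeta_q'(0).
\end{equation}
L\"uck, Schick and Thielmann \cite[Theorem 0.2]{LST} computed it for bundles of closed oriented manifolds under a unimodularity assumption, and they asked about manifolds with boundary. If base and fiber both have boundary, then the total space has corners. Our main result covers this case and all others.

\begin{theorem}\label{main}
Let $F\to E\xrightarrow{f}B$ be a smooth fiber bundle of compact manifolds with corners, and let $V$ be a flat vector bundle of rank $r$ over $E$. For arbitrary Riemannian metrics on $E$, $B$ and $V$ we have
\begin{align*}
\rho_\an(E;V)={}&\int_B\rho_\an(F_b;V)\,d\mu_B+\sum_q(-1)^q\rho_\an(B;H^q(F;V))+\rho^\LS(f)\\
&+\int_{N(E)}\theta(V)\wedge\widetilde U(f)+r\cdot A(f),
\end{align*}
where $A(f):=A(E)-\int_BA(F_b)\,d\mu_B-\chi(F)A(B)$.
\end{theorem}

We go through the terms. The fibers $F_b$ carry the metrics induced from $E$. Cohomology always carries the inner product of harmonic forms, and this gives the metric on the flat bundle $H^q(F;V)$ over $B$. For a graded vector space put $\det H^*=\bigotimes_q(\det H^q)^{(-1)^q}$. The Leray--Serre spectral sequence gives, up to sign, an isomorphism
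\[
\lambda_f:\det H^*(B;H^*(F;V))\longrightarrow\det H^*(E;V),
\]
and $\rho^\LS(f)$ is the logarithm of its norm, as in \cite[Appendix A]{LST}.

Let $S=S_k(M)$ be the stratum of codimension $k$ of an $n$-manifold $M$, and $m=n-k$. At each point of $S$ the inward pointing normal vectors form a simplicial cone $C$ in the normal space. We work in the commutative algebra $\bigoplus_j\bigwedge^jT^*S\otimes\bigwedge^jT^*S$. It contains the curvature $\cR=\sum_{a<b,\,c<d}\cR_{abcd}\,e^ae^b\otimes e^ce^d$ of $S$, where $\cR_{abab}$ is the sectional curvature. It also contains the components of the second fundamental form $\Lambda(X,Y)=(\nabla_XY)^\perp$. For a formal power series $p$ on the normal space define a density on $S$ by
\[
\{p\}:=(2\pi)^{-m/2}\cdot\big(\text{coefficient of }e^1\cdots e^m\otimes e^1\cdots e^m\text{ in }e^{\cR}p(\Lambda)\big)\cdot d\mathrm{vol}_S .
\]
Thus $\{1\}$ is the Pfaffian $\Pf_S$. Let $C^\vee=\{\xi\mid\langle\xi,C\rangle\ge0\}$ be the dual cone. The \emph{Gauss--Bonnet measure} $\mu_M$ is given on each stratum by
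\begin{equation}\label{GB}
d\mu_M=\{\Phi_C\},\qquad\Phi_C(v):=(2\pi)^{-k/2}\int_{C^\vee}e^{-|\xi-v|^2/2}\,d\xi .
\end{equation}
By the theorem of Allendoerfer and Weil \cite{AW} its total mass is $\chi(M)$.

The closed $1$-form $\theta(V)$ is $d\ln|s|_h$ for a local flat section $s$ of $\det V$. The metric $h$ is \emph{unimodular} if $\theta(V)=0$. The set $N(E)\subset T^*E$ is the outward conormal cycle. The form $\widetilde U(f)$ transgresses between the Mathai--Quillen Thom forms of the Levi-Civita connection and of the direct sum of the connections of base and fiber. Details are in Section \ref{s5}. For closed $E$ the corresponding term is the integral of $\theta(V)$ against the Chern--Simons form of the Pfaffian, and it vanishes in odd dimensions.

The boundary term $A(M)$ comes from the following version of the Cheeger--M\"uller theorem. For unimodular $h$, let $\rho_\tp(M;V)$ be the Milnor torsion of a triangulation with respect to the harmonic inner product on cohomology \cite[Section 3]{LST}.

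\begin{theorem}\label{CM}
There is exactly one way to assign to each Euclidean simplicial cone $C$ a formal power series $a_C$ on its span, smoothly in $C$ and invariantly under isometries, such that
\[
\rho_\an(M;V)=\rho_\tp(M;V)+r\cdot A(M),\qquad A(M):=\sum_k\int_{S_k(M)}\{a_C\},
\]
holds for every compact Riemannian manifold with corners and every flat bundle with unimodular metric. Moreover:
\begin{enumerate}
\item[(a)] $a_{\{0\}}=0$, and $a_{C\times C'}=a_C\,\Phi_{C'}+\Phi_C\,a_{C'}$ for orthogonal products;
\item[(b)] for $C=[0,\infty)$,
\[
a_C(v)=\frac{\ln2}4+\frac14\int_0^v\big(2\Phi_C(u)-e^{-u^2/2}\big)\frac{du}u;
\]
\item[(c)] for a plane cone of angle $\vartheta$ we have $a_C(0)=\frac14\ln(\pi/\vartheta)$.
\end{enumerate}
\end{theorem}

So $A(M)$ is an integral over the boundary strata, and Theorem \ref{main} reduces to the formula of \cite{LST} under the assumptions made there. Properties (a) and (b) give $A(M)$ explicitly whenever the corners are right-angled, however the faces are curved. For a surface with geodesic curvature $\kappa$ and interior angles $\vartheta_j$ we get
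\[
A(M)=\frac1{4\pi}\int_{\partial M}\kappa\,ds+\frac14\sum_j\ln\frac\pi{\vartheta_j}.
\]
For an annulus fibered over a circle this gives $A(f)=\frac1{4\pi}\int_{\partial E}\kappa\,ds$. Hence the last term of Theorem \ref{main} cannot be dropped. For general cones our proof expresses each coefficient of $a_C$ through convergent integrals of traces on flat cones. We do not evaluate these in closed form beyond (a)--(c).

We record three consequences. Call a metric \emph{straight} if the boundary hypersurfaces are totally geodesic and meet orthogonally. Product metrics near the boundary are examples. Let $\partial^1M$ be the manifold of pairs consisting of a boundary point and a local boundary hypersurface through it.

\begin{corollary}\label{straight}
For a straight metric $A(M)=\frac{\ln2}4\chi(\partial^1M)$. If the metrics on $E$, $B$ and all fibers are straight and $h$ is unimodular, then
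\[
\rho_\an(E;V)=\int_B\rho_\an(F_b;V)\,d\mu_B+\sum_q(-1)^q\rho_\an(B;H^q(F;V))+\rho^\LS(f).
\]
\end{corollary}

\begin{corollary}\label{acyclic}
Let $B$ be connected, $h$ unimodular and $H^*(F;V)=0$. Then for every $b\in B$
\[
\rho_\an(E;V)-rA(E)=\chi(B)\cdot\big(\rho_\an(F_b;V)-rA(F_b)\big).
\]
\end{corollary}

\begin{corollary}\label{anomaly}
Let $g_0,g_1$ be metrics on $M$, let $h$ be arbitrary, and let $f$ be the identity $(M,g_1)\to(M,g_0)$. Let $|\cdot|_i$ be the harmonic norms on $\det H^*(M;V)$. Then
\[
\rho_\an(M,g_1;V)-\rho_\an(M,g_0;V)=\ln\frac{|\cdot|_1}{|\cdot|_0}+\int_{N(M)}\theta(V)\wedge\widetilde U(f)+r\big(A(M,g_1)-A(M,g_0)\big).
\]
\end{corollary}

The closest earlier results are the following. For closed manifolds, Ma \cite{Ma} proved a fibration formula for analytic torsion forms with arbitrary flat bundles. Its degree zero part already removes the unimodularity assumption of \cite{LST}, at the cost of the Chern--Simons term. We do not treat torsion forms of higher degree. Theorem \ref{CM} is due to Cheeger \cite{Ch}, M\"uller \cite{Mu1,Mu2} and Bismut--Zhang \cite{BZ} for closed manifolds. For smooth boundary it is due to Lott--Rothenberg \cite{LR}, L\"uck \cite{Lu} and Vishik \cite{Vi} in the product case, and to Br\"uning--Ma \cite{BM1,BM2} in general. Property (b) is the formula of Br\"uning and Ma. Albin, Rochon and Sher \cite{ARS} treat wedge singularities of depth one. In dimension two, heat expansions at curved corners are studied in \cite{NRS,LS} and determinants of geodesic polygons in \cite{Ka}; we claim no novelty for polygons. We know of no earlier result of the type of Theorem \ref{main} or \ref{CM} for general corners in higher dimensions.

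The proof in \cite{LST} rests on the Cheeger--M\"uller theorem and the anomaly formula, and here we must first supply both. The difficulty is that the singularities of eigenforms depend on the dihedral angles, which vary along the faces. We never look at these singularities. The graph of $d$ does not depend on the metric, so the orthogonal projection onto it depends smoothly on the metric in the $L^\infty$-norm. A related principle appears in \cite{AKM}. This yields local trace expansions without logarithms. We identify their constant terms by Gilkey's method of counting indices \cite{Gi}. Then we prove an excision property by a reflection argument modelled on those of Vishik \cite{Vi} and Lesch \cite{Le}. Excision reduces both theorems to small pieces, on which all bundles are trivial.

The sections are:
\begin{center}
\begin{tabular}{ll}
\ref{s1}.&Resolvent traces on manifolds with corners\\
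\ref{s2}.&The local Gauss--Bonnet theorem\\
\ref{s3}.&Torsion and excision\\
\ref{s4}.&The boundary term\\
\ref{s5}.&The fiber bundle formula
\end{tabular}
\end{center}

\section{Resolvent traces on manifolds with corners}\label{s1}

This section shows that \eqref{def} makes sense and computes its variation. We use two standard facts, valid on compact Lipschitz manifolds \cite{GMM}: smooth forms are a core for the maximal $d$, and the cohomology of $d$ is $H^*(M;V)$.

Let $(\Omega,d)$ be a Hilbert complex and $0<\ep\le1$. Put
\[
R=R_\ep=(1+\ep^2\Delta)^{-1},\quad P=(1+\ep^2d^*d)^{-1},\quad P'=(1+\ep^2dd^*)^{-1},\quad T=\ep\,dR .
\]
Then $R=P+P'-1$, and the orthogonal projection of $\Omega\oplus\Omega$ onto the graph of $\ep d$ is
\[
\Pi=\begin{pmatrix}P&T^*\\T&1-P'\end{pmatrix}.
\]
Let the inner product move in a smooth family of equivalent ones, with $\frac d{ds}\langle u,v\rangle=\langle\alpha u,v\rangle$ and $\alpha$ of degree zero. The range of $\Pi$ is fixed. Differentiating the condition that $w-\Pi w$ be orthogonal to it gives $\dot\Pi=\Pi\alpha(1-\Pi)$. In particular
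\begin{equation}\label{dot}
\begin{gathered}
\dot R=R\alpha P'-P\alpha R-T^*\alpha T+T\alpha T^*,\\
\dot T=T\alpha(1-P)-(1-P')\alpha T,\qquad (T^*)^{\textstyle\cdot}=T^*\alpha P'-P\alpha T^* .
\end{gathered}
\end{equation}
We call $R$, $T$ and $T^*$ \emph{small factors}. By \eqref{dot}, differentiating a product never lowers the number of small factors.

A \emph{space} will be an $n$-manifold with a flat bundle, or a translated quadrant in $\rr^n$ with a trivial bundle. It carries an inner product on forms given by a measurable, degree preserving matrix function $G$, with $G$ and $G^{-1}$ bounded. The constants below are uniform as long as these bounds are. We write $1_K$ for characteristic functions, $\|\cdot\|_p$ for Schatten norms, and put $p=n+1$.

\begin{lemma}\label{est}
\begin{enumerate}
\item[(a)] $\|1_{K'}\Pi1_K\|=O(e^{-c\dist(K,K')/\ep})$ for some $c>0$.
\item[(b)] If two spaces agree on the $\varrho$-neighborhood of $K$, where $\varrho\ge\ep$, then their projections satisfy $\|(\Pi-\Pi')1_K\|=O(e^{-c\varrho/\ep})$.
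\item[(c)] $\|1_K(1+\Delta)^{-1/2}\|_p=O(1)$ if $K$ is a unit cube in a quadrant, or if $K$ is the whole of a compact manifold.
\end{enumerate}
On a compact manifold this remains true if the inner product is non-local on a subset $Z^+$, provided that forms on $Z^+$ are orthogonal to forms on the complement and $Z^+$ counts as one point when measuring distances.
\end{lemma}

\begin{proof}
For a bounded Lipschitz function $\varphi$ the operator $J_\varphi(u,v)=(\varphi u,\varphi v+\ep\,d\varphi\wedge u)$ preserves the graph of $\ep d$. In the non-local case we only use functions which are constant on $Z^+$.

(a) This is the argument of Combes and Thomas \cite{CT}. Let $\varphi=e^{2\psi}$ with $\|2\ep\,d\psi\wedge\|\le\frac12$. From $\langle\Pi w,J_\varphi\Pi w\rangle=\langle w,J_\varphi\Pi w\rangle$ we get $\|e^\psi\Pi w\|\le3\|e^\psi w\|$. Take for $\psi$ a truncation of $c\dist(\cdot,K)/\ep$.

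(b) Let $\varphi$ be supported in the common region, equal to $1$ on the $\varrho/2$-neighborhood of $K$, with $|d\varphi|=O(1/\varrho)$. Then $J_\varphi$ maps either graph to the other, so $J_\varphi^*$ does the same for their orthogonal complements. If $w$ is supported in $K$, then (a) gives
\[
w=J_\varphi\Pi w+J_\varphi^*(1-\Pi)w+O(e^{-c\varrho/\ep})\|w\|.
\]
Apply $\Pi'$ and use (a) once more.

(c) On a Euclidean box this follows by separation of variables. The positive eigenvalues of $d^*d$ are the min-max values of $\|du\|^2/\dist(u,\ker d)^2$ on $\dom d/\ker d$ (compare \cite{Do}). So passing to an equivalent inner product changes them by bounded factors. Finally, multiplication by a cut-off function maps $\dom d\cap\dom d^*$ boundedly into the corresponding space of a box.
\end{proof}

From now on $\ell=2n+3$ and $\square=[-1,0]^n$.

\begin{lemma}\label{traces}
\begin{enumerate}
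\item[(a)] On a quadrant, with $\ep=1$, consider a product of $1_\square$, entries of $\Pi$, and multiplication operators of polynomial growth, containing at least $\ell$ small factors. Its trace is bounded in terms of the growth bounds. It changes by $O(e^{-c\varrho})$ if the quadrant is altered only at distance $\ge\varrho$ from $\square$.
\item[(b)] If two spaces agree near a compact set $K$, and $\beta=1_K\beta1_K$ is a bounded operator, then the two values of $\Tr(\beta R_\ep^\ell)$ differ by $O(\ep^\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide the spaces into pieces of fixed size and expand the product into blocks. The blocks of a small factor have $\|\cdot\|_p=O(\ep^{-2})$ by Lemma \ref{est}(c). Since $\|X\|_{2p}^2\le\|X\|_p\|X\|$, they decay exponentially in $\|\cdot\|_{2p}$ by Lemma \ref{est}(a). H\"older's inequality, applied to $2p=\ell-1$ small factors, gives the bound. In a comparison of two spaces, chains of blocks which travel half way to the end of the common region contribute exponentially little. In the other chains replace the factors one at a time by Lemma \ref{est}(b). At each step $2p$ small factors remain available.
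\end{proof}

Write the points of $Q=\rr^m\times[0,\infty)^k$ as $x=(y,z)$. For $I\subset\{1,\dots,k\}$ let $Q_I$ be the face on which $z_i=0$ for $i\in I$. In charts, $V$ is always trivialized by a flat frame. A \emph{differential polynomial of weight $w$} in some fields is a polynomial in their partial derivatives, of total order $w$ in every monomial, whose coefficients are smooth functions of the fields.

\begin{proposition}\label{exp}
For a smooth endomorphism $\beta$ of $\bigwedge^*T^*M\otimes V$ there is an expansion
\[
\Tr(\beta R_\ep^\ell)\sim\sum_{j\ge-n}c_j\ep^j\qquad(\ep\to0),
\]
locally uniformly in smooth families of data. If $\beta$ is supported in a chart, then $c_0=\sum_I\int_{Q_I}\cP_I$. Here $\cP_I$ is a universal differential polynomial in $(G,\beta)$ of weight $\dim Q_I$, linear in $\beta$.
\end{proposition}

\begin{proof}
We may assume that $\beta$ has small support in a chart. Extend $G$ smoothly from a neighborhood of this support to $\rr^n$, positive and constant outside a compact set, and extend $\beta$ with compact support. By Lemma \ref{traces}(b) we may replace $M$ by $Q$.

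For $\tau\in[0,\infty]^k$ let $Q(\tau)=\{\xi\in\rr^n\mid\xi_{m+i}\ge-\tau_i\}$. Let $R(\ep,x,\tau)$ be the operator $(1+\Delta)^{-1}$ on $Q(\tau)$ for the matrix function $\xi\mapsto G(x+\ep\xi)$. Put
\[
\kappa(\ep,x,\tau)=\Tr\big(1_\square(\xi)\,\beta(x+\ep\xi)\,R(\ep,x,\tau)^\ell\big).
\]
Each point of $Q$ lies in $x+\ep\square$ for a set of $x\in Q$ of volume $\ep^n$. Hence rescaling gives
\[
\Tr(\beta R_\ep^\ell)=\ep^{-n}\int_Q\kappa(\ep,x,z/\ep)\,dx .
\]

For $\ep>0$ the function $G(x+\ep\,\cdot)\in L^\infty$ depends smoothly on $(\ep,x)$. Its derivatives grow polynomially in $\xi$, uniformly in $\ep$ and $x$. By \eqref{dot}, every derivative of $\kappa$ in $(\ep,x)$ is a sum of traces as in Lemma \ref{traces}(a), and so is uniformly bounded. Thus $\kappa$ is smooth up to $\ep=0$.

Apply the same estimate along the segment from $G(x)$ to $G(x+\ep\xi)$, on which $\alpha=O(\ep|\xi|)$. It shows that the derivatives at $\ep=0$ are given by the same traces with $G$ frozen at $x$. Therefore $\partial_\ep^j\partial_x^\gamma\kappa(0,x,\tau)$ is a differential polynomial in $(G,\beta)$ of weight $j+|\gamma|$.

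Let $\tau^J$ be obtained from $\tau$ by setting $\tau_i=\infty$ for $i\notin J$, and put
\[
\kappa_I(\ep,x,\tau_I)=\sum_{J\subset I}(-1)^{|I\setminus J|}\kappa(\ep,x,\tau^J).
\]
Then $\kappa=\sum_I\kappa_I$. Pairing the terms with and without a given $i\in I$, Lemma \ref{traces}(a) shows that $\kappa_I$ and all its $(\ep,x)$-derivatives decay exponentially in $|\tau_I|$. The substitution $z_I=\ep\tau_I$ yields
\[
\Tr(\beta R_\ep^\ell)=\sum_I\ep^{-\dim Q_I}\int_{Q_I}\int_{[0,\infty)^I}\kappa_I(\ep,x+\ep\tau_I,\tau_I)\,d\tau_I\,dx .
\]
The double integrals are smooth up to $\ep=0$, and Taylor's formula gives all claims.
\end{proof}

We write $c(\beta)$ for the constant term of the supertrace $\Str(\beta R_\ep^\ell)$.

Let $\mathsf N$ be the degree operator and $\pi$ the harmonic projection. For any Hilbert complex with $(1+\Delta)^{-\ell}$ of trace class define
\[
\rho_\ep=\frac12\int_{\ep^2}^\infty\Str\big(\mathsf N((1+t\Delta)^{-\ell}-\pi)\big)\frac{dt}t .
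\]
Let $|\cdot|$ be the harmonic norm on the determinant line of cohomology, and put $\|\cdot\|_\ep=e^{-\rho_\ep}|\cdot|$. In the same way $\rho_\an$ defines the \emph{Ray--Singer norm} $\|\cdot\|_\an=e^{-\rho_\an}|\cdot|$, and $\rho_\tp$ defines the \emph{Milnor norm} $\|\cdot\|_\tp=e^{-\rho_\tp}|\cdot|$. The latter does not depend on $g$, nor on the triangulation \cite{Cha}.

Call a function of $\ep$ \emph{negligible} if, up to $o(1)$, it is a linear combination of $\ep^{-1},\dots,\ep^{-n}$ and $\ln\ep^2+\sum_{j=1}^{\ell-1}1/j$. A negligible constant is zero.

\begin{lemma}\label{var}
\begin{enumerate}
\item[(a)] The functions $\zeta_q$ are meromorphic on $\mathbb C$ and holomorphic at $0$, and $\rho_\ep-\rho_\an$ is negligible. For a finite-dimensional complex, $\rho_\ep$ differs from the Milnor torsion by a negligible function.
\item[(b)] Under a change of inner product, $\frac d{ds}\ln\|\cdot\|_\ep=\frac12\Str(\alpha R_\ep^\ell)$. Hence $\frac d{ds}\ln\|\cdot\|_\an=\frac12c(G^{-1}\dot G)$ for a smooth family of metrics $(g,h)$.
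\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Mellin transform of $\Tr((1+t\Delta^q)^{-\ell}-\pi)$ is $\Gamma(s)\Gamma(\ell-s)\Gamma(\ell)^{-1}\zeta_q(s)$. By Proposition \ref{exp} it continues meromorphically, with at most a simple pole at $0$. The factor in front of $\zeta_q$ is $s^{-1}-\sum_{j=1}^{\ell-1}1/j+O(s)$. Comparing Laurent coefficients at $0$ gives the claim. The same computation works in finite dimensions.

(b) Let $t=\ep^2$, $u=t\,d^*dR^{\ell+1}$ and $v=t\,dd^*R^{\ell+1}$. Insert \eqref{dot} into $\Str(\mathsf N\dot RR^{\ell-1})$. The first two terms give $\Str(\mathsf N\alpha(u-v))$. The third gives $\Str((\mathsf N-1)\alpha v)$ and the fourth $-\Str((\mathsf N+1)\alpha u)$. Therefore
\[
\frac d{ds}\Str(\mathsf NR^\ell)=-\ell\Str(\alpha(u+v))=t\frac\partial{\partial t}\Str(\alpha R^\ell).
\]
Integration gives $\dot\rho_\ep=\frac12\Str(\alpha(\pi-R_\ep^\ell))$. A harmonic form minimizes the norm in its class, so $\frac d{ds}\ln|\cdot|=\frac12\Str(\alpha\pi)$. This proves the first formula. For the second, integrate it in $s$ and compare constant terms.
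\end{proof}

\section{The local Gauss--Bonnet theorem}\label{s2}

Here we determine how the Ray--Singer norm depends on $h$. The two lemmas of invariant theory which we need will be used again in Section \ref{s4}.

Let $\phi$ denote either a section of $\End V$ or a symmetric $2$-tensor. A \emph{local functional} $\cF(\phi)$ is linear in $\phi$ and natural in $(M,g,V,h)$, and for $\phi$ supported in a chart it equals $\sum_I\int_{Q_I}\cP_I$. Here the $\cP_I$ are universal differential polynomials in $(g,h,\phi)$ of weight $\dim Q_I$. We say that $\cF$ \emph{lives in codimension $k$} if it vanishes whenever the support of $\phi$ misses the strata of codimension $\ge k$.

Integrate by parts along the faces, beginning with the largest. We may then assume that $\cP_I$ contains derivatives of $\phi$ only in the variables $z_i$, $i\in I$. In this form the $\cP_I$ are determined by $\cF$. So if $\cF$ lives in codimension $k$, then in a chart $\rr^m\times[0,\infty)^k$ we have
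\begin{equation}\label{normal}
\cF(\phi)=\int_S\sum_\gamma\langle\cP_\gamma,\partial_z^\gamma\phi\rangle\,dy,\qquad S=\{z=0\},
\end{equation}
with unique universal $\cP_\gamma$ of weight $m-|\gamma|$.

The indices $a,b,c,d$ refer to $y$ and are called \emph{tangential}; the indices $i,j$ refer to $z$. A chart is \emph{adapted} if $g_{ai}=0$ on $S$. A substitution $y\mapsto y+\sum z_iw_i(y)$ makes any chart adapted, and changing the coordinates $y$ alone keeps it adapted. In an adapted chart we put, along $S$,
\[
\Gamma_{ij}=g_{ij},\qquad L_{iab}=\partial_ig_{ab}=-2\langle\Lambda_{ab},\partial_i\rangle .
\]
The vectors $\partial_i$ span the edges of $C$. So $(\Gamma,L)$, taken up to permuting and rescaling these vectors, is the same as $(C,\Lambda)$. The fields $\Gamma>0$ and $L$ can be changed freely without changing the induced metric $g_S$. A symmetric tensor $\phi$ is \emph{transversal} if $\phi_{ab}=\phi_{ai}=0$ on $S$.

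Call a polynomial \emph{saturated} if each of its monomials contains every tangential index exactly twice.

\begin{lemma}\label{count}
Let $\cF$ live in codimension $k$. Suppose that $\cF(\phi)=0$ whenever $M=S^1\times M'$ is a Riemannian product and $V,h,\phi$ are pulled back from $M'$. In the tensor case let $\phi$ be transversal. Consider the integrand of \eqref{normal} at the origin of an adapted chart in which $y$ are geodesic normal coordinates on $S$. It is a saturated polynomial in $\cR_{abcd}$, $L_{iab}$ and the following variables, in which it is linear: the entries of $\phi$ in the endomorphism case, and $\phi_{ij}$, $\partial_i\phi_{ab}$ in the tensor case. Its coefficients are smooth functions of $\Gamma$ and $h$.
\end{lemma}

\begin{proof}
At first assume only that the chart is adapted and $g_{ab}=\delta_{ab}+O(|y|^2)$ on $S$. The derivatives of $g$, $h$ and $\phi$ at the origin which are not forced to vanish are independent variables.

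Setting to zero all variables which contain the index $a$ gives the general jet of a product. Such a jet is realized on some $S^1\times M'$. By the hypothesis and the uniqueness of \eqref{normal}, every monomial contains $a$. By invariance under $y_a\mapsto-y_a$ it contains $a$ at least twice.

Define the \emph{excess} of a variable as twice its order minus the number of its tangential indices. The total order of a monomial is $m$, so its total excess is at most $0$. The variables $\partial_ag_{bc}$ and $\partial_ag_{bi}$ vanish, as do $\phi_{ab}$ and $\phi_{ai}$ in the tensor case. All remaining variables have excess $\ge0$. Equality holds only for $\partial_a\partial_bg_{cd}$, $\partial_ig_{ab}$ and the variables of $\phi$ listed above. So only these occur, and the polynomial is saturated. In geodesic normal coordinates $\partial_a\partial_bg_{cd}$ is linear in $\cR$.
\end{proof}

A density on the strata is \emph{of Euler type} if it equals $\{p_C\}$, with $p_C$ depending smoothly and invariantly on $C$. Such a density vanishes wherever the manifold is a Riemannian product with a line along the stratum.

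\begin{lemma}\label{euler}
\begin{enumerate}
\item[(a)] A saturated $O(m)$-invariant polynomial in $\cR$ and $\Lambda$ equals $\{p\}$ for a unique polynomial $p$ whose terms have degree $\le m$ and $\equiv m \bmod 2$.
\item[(b)] Let a density of Euler type on $n$-manifolds have total integral zero on $S\times[0,1]^j$, for all closed $S$, all $j\le k$ and all metrics. Then it vanishes on strata of codimension $\le k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Polarizing a multihomogeneous component gives an $O(m)$-invariant linear form on $(\rr^m)^{\otimes2m}$ which vanishes on $(\rr^{m-1})^{\otimes2m}$. By Weyl's second main theorem \cite{We} it is a combination of products of two determinants. Such a product gives zero unless each determinant takes one slot of every $\Lambda$ and two slots of every $\cR$. By the Bianchi identity all ways of doing this are proportional. This gives $p$. For uniqueness, evaluate on $\cR=t\,g_S^2$ and $\Lambda=v\,g_S$ with $t\in\rr$ and $v$ a normal vector.

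(b) By induction assume that the density vanishes in codimension less than $j$. Its integral over the stratum of codimension $j$ is then zero. Vary $(\Gamma,L)$ near one point, keeping $g_S$ fixed. No derivatives of $(\Gamma,L)$ occur, so the density does not depend on $(\Gamma,L)$. Hence it is a constant multiple of $\Pf_S$. Taking a sphere for $S$ shows that it is zero.
\end{proof}

\begin{theorem}\label{localGB}
For every smooth section $\phi$ of $\End V$ we have $c(\phi)=\int_M\tr\phi\;d\mu_M$. Consequently, if $h_0,h_1$ are metrics on $V$ and $e^\psi$ is the ratio $|\cdot|_{h_1}/|\cdot|_{h_0}$ of their norms on $\det V$, then
\[
\ln\|\cdot\|_{\an,h_1}-\ln\|\cdot\|_{\an,h_0}=\int_M\psi\,d\mu_M .
\]
\end{theorem}

\begin{proof}
By Proposition \ref{exp}, $\cF(\phi)=c(\phi)-\int\tr\phi\,d\mu_M$ is a local functional. It satisfies the product hypothesis of Lemma \ref{count}. Indeed, on $S^1\times M'$ the measure vanishes, and exterior multiplication by the volume form of $S^1$ cancels the supertrace.

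Suppose that $\cF$ lives in codimension $k$, which is trivially true for $k=0$. By Lemma \ref{count} the integrand of \eqref{normal} involves no derivatives of $h$ or $\phi$. We may therefore compute it for constant $h$, when $V$ is locally an orthogonal sum of trivial lines. It follows that the integrand is $\tr\phi$ times a natural density which does not depend on $V$. By Lemma \ref{euler}(a) this density is of Euler type.

For $V=\rr$ we have $\Str R_\ep^\ell=\chi(M)=\mu_M(M)$, so $\cF(1)=0$. By Lemma \ref{euler}(b) the density vanishes, and $\cF$ lives in codimension $k+1$. By induction $\cF=0$. The second claim follows from Lemma \ref{var}(b) with $\phi=h^{-1}\dot h$.
\end{proof}

\section{Torsion and excision}\label{s3}

The aim of this section is to reduce identities between torsions to small pieces of a manifold.

A \emph{cut} of $M$ is a smooth function $u$ which has $0$ as a regular value on each stratum. It splits $M$ into the manifolds $X=\{u\ge0\}$ and $Z=\{u\le0\}$. They meet in $Y=\{u=0\}$, which has a bicollar. Two cut manifolds $(M_1,X_1)$ and $(M_2,X_2)$ form an \emph{excision pair} if neighborhoods of $Z_1$ and $Z_2$ are identified, together with the cuts, metrics and flat bundles. The long exact sequences then give isomorphisms
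\begin{equation}\label{les}
\det H^*(M_i;V)\otimes\det H^*(X_i;V)^{-1}\cong\det H^*(Z,Y;V).
\end{equation}

\begin{proposition}\label{exc}
For an excision pair, the Ray--Singer norms induce by \eqref{les} the same norm on $\det H^*(Z,Y;V)$ for $i=1$ and $i=2$.
\end{proposition}

\begin{proof}
We drop the index $i$ for the moment. Let $(\Omega,d)$ and $(\Omega'',d'')$ be the maximal complexes of $M$ and $X$. Let $(\Omega',d')$ be the subcomplex of forms vanishing on $X$; it is the same for both $i$. As Hilbert spaces $\Omega=\Omega'\oplus\Omega''$. Put $d_0=d'\oplus d''$.

Let $\sigma$ be the reflection of a bicollar of $Y$ inside the common region, lifted to $V$ by parallel transport. Let $\varphi$ be supported in the bicollar and equal to $1$ near $Y$. Define bounded operators $\Omega''\to\Omega'$ by
\[
W_0u=\varphi\,\sigma^*u,\qquad K_0u=d\varphi\wedge\sigma^*u,
\]
and extend them by zero on $\Omega'$. For smooth $u$ on $X$ the two parts of $u+W_0u$ have the same pull-back to $Y$. Hence $u+W_0u\in\dom d$, with differential $(1+W_0)d''u+K_0u$. By density this holds for all $u\in\dom d''$. It follows that $1+W_0$ is an isomorphism of complexes $(\Omega,d_0+K_0)\to(\Omega,d)$, and that $d'K_0=-K_0d''$.

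By min-max and bounded perturbation, $\Omega'$ also satisfies $\|(1+\Delta)^{-1/2}\|_p<\infty$. By the five lemma its cohomology is $H^*(Z,Y;V)$.

Let $\pi',\pi''$ be the harmonic projections of $\Omega',\Omega''$. Let $\gamma',\gamma''$ be the bounded operators $d^*\Delta^{-1}$, so that $d\gamma+\gamma d=1-\pi$ in each complex. If $W:\Omega''\to\Omega'$ is bounded and preserves domains, and $d'W-Wd''$ is bounded, then $1+W$ is an isomorphism from $d_0+K+d'W-Wd''$ to $d_0+K$. Use this first with $W_1=-\gamma'K_0$, which replaces $K_0$ by $\pi'K_0$. Use it then with $W_2=\pi'K_0\gamma''$, which replaces $\pi'K_0$ by $\pi'K_0\pi''$. We obtain an isomorphism
\[
1+W_0+W_1+W_2:(\Omega,d_0+\pi'K_0\pi'')\longrightarrow(\Omega,d)
\]
which is the identity on the subcomplex $\Omega'$ and on the quotient $\Omega''$.

The source is the orthogonal sum of the acyclic parts of $\Omega'$ and $\Omega''$ and of the finite-dimensional complex of their harmonic forms. The differential of the latter is the connecting homomorphism. By Lemma \ref{var}(a), the value of $\ln\|\cdot\|_\ep$ for the source is thus the sum of its values for $\Omega'$ and $\Omega''$ under \eqref{les}, up to a negligible function.

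The source is isometric to $(\Omega,d)$ with the Hilbert norm $\|(1-W_0-W_1-W_2)u\|$. We join this to the original Hilbert norm in two steps and apply Lemma \ref{var}(b).

First use $\|(1-s(W_0+W_1))u\|$ for $0\le s\le1$. Let $Z^+$ be the union of $Z$ and the bicollar. The operator $W_0+W_1$ acts only on forms on $Z^+$ and is the same for both $i$. So the same is true of $\alpha$. By Lemma \ref{traces}(b), the changes of $\ln\|\cdot\|_\ep$ for $i=1$ and $i=2$ agree up to $O(\ep^\infty)$.

Next use $\|(1-W_0-W_1-sW_2)u\|$. Now $\alpha$ is similar to $-(W_2+W_2^*)$. This operator has finite rank and has trace zero in each degree. Hence $\Str(\alpha R_\ep^\ell)$ tends boundedly to $0$, and the change is $o(1)$.

Now subtract the results for $i=1$ and $i=2$. The contribution of $\Omega'$ cancels. So the logarithm of the ratio of the two norms in question is negligible, and hence zero.
\end{proof}

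A real valued function $D$ is \emph{excisive} if $D(\emptyset)=0$ and
\[
D(M_1)-D(X_1)=D(M_2)-D(X_2)
\]
for all excision pairs on which it is defined. Integrals of local densities over the strata are excisive. The Milnor norm also satisfies Proposition \ref{exc}, since it induces the Milnor norm of $(Z,Y)$ by \cite[Theorem 3.2]{Mi}. So $\rho_\an-\rho_\tp$ is excisive.

A \emph{domain} in $M$ is a submanifold obtained from $M$ by repeatedly passing from a manifold to the part $X$ of a cut.

\begin{lemma}\label{frag}
Let $D$ be an excisive function on the domains in $M$, and let $\mathcal U$ be an open cover of $M$. If $D$ vanishes on all domains contained in a member of $\mathcal U$, then $D(M)=0$.
\end{lemma}

\begin{proof}
Choose a smooth partition of unity $\psi_1,\dots,\psi_N$ with $\psi_j$ supported in some $U_j\in\mathcal U$. For generic $t\in(0,1)$ all the sets $M_j=\{\psi_1+\dots+\psi_j\ge t\}$ are domains, by Sard's theorem. We have $M_0=\emptyset$ and $M_N=M$.

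Let $u_j$ be supported in $U_j$ and equal to $1$ near the support of $\psi_j$. For generic $t'\in(0,1)$ the function $u_j-t'$ cuts both $M_j$ and $M_{j-1}$. These two domains coincide outside the support of $\psi_j$, so we get an excision pair. Both parts $X$ lie in $U_j$. Hence $D(M_j)=D(M_{j-1})$.
\end{proof}

Put $\delta(M)=\rho_\an(M;\rr)-\rho_\tp(M;\rr)$.

\begin{proposition}\label{rank}
If $h$ is unimodular, then $\rho_\an(M;V)-\rho_\tp(M;V)=r\,\delta(M)$.
\end{proposition}

\begin{proof}
The difference of the two sides is excisive. Over a contractible open set $V$ is trivial, and $h$ has constant determinant. Replace $h$ by a constant metric with the same determinant. This changes neither the Milnor norm nor, by Theorem \ref{localGB}, the Ray--Singer norm. So the claim holds on domains in such sets, and Lemma \ref{frag} applies.
\end{proof}

\section{The boundary term}\label{s4}

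In this section we complete the proof of Theorem \ref{CM} by writing $\delta(M)$ as an integral over the boundary strata.

The Cheeger--M\"uller theorem \cite{Ch,Mu1,BZ} says that $\delta(M)=0$ for closed $M$, orientable or not. A direct calculation gives $\delta([0,1])=\frac12\ln2$. The maximal complex of a Riemannian product is the tensor product of those of the factors. So the usual product formulas for both torsions give
\begin{equation}\label{prod}
\delta(M\times M')=\delta(M)\chi(M')+\chi(M)\delta(M').
\end{equation}

\begin{lemma}\label{construct}
For each $n$ there are densities $\omega_k$ of Euler type on the strata $S_k$ of $n$-manifolds with the following two properties. Where $C$ is an orthant and $\Lambda=0$, we have $\omega_k=k\,2^{-k-1}\ln2\cdot\Pf_S$. The number $D(M)=\delta(M)-\sum_k\int_{S_k}\omega_k$ does not depend on $g$.
\end{lemma}

\begin{proof}
Suppose that $\omega_0,\dots,\omega_{k-1}$ have been constructed, and put $D_k=\delta-\sum_{j<k}\int\omega_j$. By Lemma \ref{var}(b) and Proposition \ref{exp}, the derivative $D_k'(\phi)$ in the direction $\dot g=\phi$ is a local functional. Our induction hypothesis is that it lives in codimension $k$. This is empty for $k=0$.

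\emph{Construction of $\omega_k$.} By \eqref{prod}, $D_k$ vanishes on products $S^1\times M'$. So Lemma \ref{count} applies. For transversal $\phi$ in an adapted chart it gives
\[
D_k'(\phi)=\int_S\eta(\dot\Gamma,\dot L).
\]
Here $\eta$ is a saturated $1$-form on the convex set of pairs $(\Gamma,L)$, with $\cR$ as a parameter. Transversal variations keep the chart adapted and leave $g_S$ fixed. Since second derivatives of $D_k$ commute, $\int_Sd\eta(\phi_1,\phi_2)=0$ for all transversal $\phi_1,\phi_2$. Multiplying $\phi_1$ by cut-off functions shows $d\eta=0$.

Let $\omega_k$ be the primitive of $\eta$ which has the prescribed value at $(\Gamma,L)=(1,0)$. It is a saturated polynomial in $\cR$ and $L$. It is invariant under $O(m)$ and under permutations of the $z_i$, because $\eta$ is.

For a cut-off function $\varphi$, the Lie derivative of $g$ along $\varphi z_i\partial_i$ is transversal. It changes $(\Gamma,L)$ by an infinitesimal rescaling of $\partial_i$, and it does not change $D_k$. Thus $\eta$ vanishes along such rescalings, and $\omega_k$ depends only on $(\cR,C,\Lambda)$. By Lemma \ref{euler}(a) it is of Euler type.

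\emph{The induction step.} The functional $D'_{k+1}$ lives in codimension $k$, and by construction it vanishes on transversal tensors. We must show that it vanishes on every $\phi$ with small support in an adapted chart $\rr^m\times[0,\infty)^k$.

After subtracting the Lie derivative of $g$ along a suitable field $\sum z_iw_i^a\partial_a$, we may assume $\phi_{ai}=0$ on $S$. Then the chart is adapted for $g+s\phi$. Put
\[
g^t=g+t\varphi\Big(g_S+\sum dz_i^2-g\Big),
\]
where the cut-off function $\varphi$ is $1$ near the support of $\phi$. The $t$-derivative is transversal, so $D_{k+1}(g^t+s\phi)$ does not depend on $t$. We may therefore assume that $g=g_S+\sum dz_i^2$ near the support of $\phi$.

Moreover $D'_{k+1}(\phi)$ depends only on the restriction $\phi_S$, since two such tensors with the same restriction differ by a transversal one. Embed a neighborhood of the support of $\phi_S$ isometrically in a closed manifold $S'$. By \eqref{normal}, $2^kD'_{k+1}(\phi)$ is the derivative of $D_{k+1}(S'\times[0,1]^k)$ along the product metrics $g_{S'}+s\phi_S+\sum dz_i^2$. For these metrics $\delta=\frac k2\ln2\cdot\chi(S')$ by \eqref{prod}. The $\omega_j$ with $j<k$ vanish, and $\int\omega_k=\frac k2\ln2\cdot\chi(S')$. So the derivative is zero, and $D'_{k+1}$ lives in codimension $k+1$.

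After the step $k=n$ we have $D'=0$.
\end{proof}

For a straight metric, $S_k(M)$ is covered $k$ times by $S_{k-1}(\partial^1M)$, and the Gauss--Bonnet measure of $\partial^1M$ is $2^{1-k}\Pf$ there. Hence for straight metrics
\begin{equation}\label{str}
\sum_k\int_{S_k}\omega_k=\frac{\ln2}4\,\chi(\partial^1M).
\end{equation}

\begin{lemma}\label{zero}
$D(M)=0$ for every manifold $M$.
\end{lemma}

\begin{proof}
The function $D$ is excisive. By Lemma \ref{frag} it suffices to treat domains in a chart. Their boundary is the union of finitely many embedded, possibly disconnected, boundary hypersurfaces $Y_1,\dots,Y_N$. We prove the claim for all manifolds with this property, by induction on $N$. For $N=0$ it is the Cheeger--M\"uller theorem, since $\omega_0=0$.

Let $Y=Y_N$ and let $M_Y$ be the double of $M$ along $Y$. Both have the same property with $N-1$ hypersurfaces, so $D(Y)=D(M_Y)=0$. The manifold $Y$ has a straight metric: restrict a reflection invariant metric from its iterated double. We have $\chi(\partial^1(Y\times[0,1]))=\chi(\partial^1Y)+2\chi(Y)$. So \eqref{prod} and \eqref{str} give $D(Y\times[0,1])=D(Y)=0$.

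Cut $M$ and $M_Y$ along the inner end of a collar of $Y$ in $M$, and let $Z$ be the rest of $M$. This is an excision pair. Its parts $X$ are diffeomorphic to $Y\times[0,1]$ and to $M$. Hence
\[
D(M)-D(Y\times[0,1])=D(M_Y)-D(M),
\]
and $D(M)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CM}]
On a stratum of dimension $m$ write $\omega_k=\{a_C^{(m)}\}$, with the polynomial $a^{(m)}_C$ normalized as in Lemma \ref{euler}(a). On a product of strata we have $\{p(v)p'(v')\}_{S\times S'}=\{p\}_S\{p'\}_{S'}$. By Lemma \ref{zero} and \eqref{prod}, the density
\[
\{a^{(m+m')}_{C\times C'}\}_{S\times S'}-\{a_C^{(m)}\}_S\{\Phi_{C'}\}_{S'}-\{\Phi_C\}_S\{a_{C'}^{(m')}\}_{S'}
\]
has total integral zero on every Riemannian product $M\times M'$. Integrate over $M'$ and apply Lemma \ref{euler}(b) to $M$. Then apply it to $M'$. We find that the density vanishes pointwise.

Taking $M'=S^2$ shows that $a_C^{(m)}$ and $a_C^{(m+2)}$ agree in degrees $\le m$. So these polynomials are truncations of the even and odd parts of a single power series $a_C$. The terms of bidegree $(m,m')$ in the same identity give (a). The main assertion now follows from Proposition \ref{rank} and Lemma \ref{zero}. Uniqueness follows from Lemma \ref{euler}.

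For manifolds with smooth boundary, L\"uck's theorem \cite{Lu} and the anomaly formula of Br\"uning and Ma \cite[Theorem 0.1]{BM1} compute $\delta(M)$. Written with double forms in place of Berezin integrals, their result is $\delta(M)=\int_{\partial M}\{a\}$, where $a$ is the series in (b). By Lemma \ref{euler}, $a_{[0,\infty)}=a$. This citation is used only for (b).

For (c), let $M$ be the lune of angle $\vartheta$ in the unit sphere. Its sides are geodesics, so $A(M)=2a_C(0)$. We have $\rho_\an=\frac12(\zeta_2'(0)-\zeta_0'(0))$, where $\Delta^0$ is the Neumann and $\Delta^2$ the Dirichlet Laplacian. By separation of variables their spectra differ only by the eigenvalues of the rotationally symmetric functions. These do not depend on $\vartheta$. Since $\rho_\tp=\frac12\ln(2\vartheta)$, the number $a_C(0)+\frac14\ln\vartheta$ is constant. At $\vartheta=\pi/2$ we have $a_C(0)=\frac14\ln2$ by Lemma \ref{construct}, and (c) follows.
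\end{proof}

\section{The fiber bundle formula}\label{s5}

We now define the Chern--Simons term and prove Theorem \ref{main} and its corollaries.

The \emph{conormal cycle} $N(M)\subset T^*M$ consists of the covectors which are $\le0$ on all inward pointing vectors. In a chart these are the covectors $-\sum t_i\,dz_i$ at $(y,z)$, with $t_i\ge0$ and $t_iz_i=0$. The coordinates $(y,z-t)$ make $N(M)$ a piecewise smooth $n$-manifold without boundary. They orient it relative to a local orientation of $M$.

A metric on $T^*M$ and a compatible connection $\nabla$ define the Mathai--Quillen Thom form $U(\nabla)$ \cite{MQ}. It is a closed $n$-form on $T^*M$, twisted by the orientation bundle of $M$, with Gaussian decay along the fibers. It is natural and multiplicative under direct sums. For the Levi-Civita connection $\nabla^M$ and a function $\psi$ on $M$,
\begin{equation}\label{MQ}
\int_{N(M)}\psi\,U(\nabla^M)=\int_M\psi\,d\mu_M .
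\end{equation}
Indeed, over $S_k$ the $k$ fiber differentials use up the normal directions in the Berezin integral defining $U$. At the covector $-\xi$, $\xi\in C^\vee$, what remains is $(2\pi)^{-n/2}e^{-|\xi|^2/2}$ times the top coefficient of $\exp(\cR^M|_S+\langle\xi,\Lambda\rangle)$. The Gauss equation $\cR^M|_S=\cR-\frac12|\Lambda|^2$ turns this into \eqref{GB}.

Choose a horizontal distribution $T^HE$ by patching those of local trivializations of $f$ with a partition of unity on $B$. Restricting covectors to $T^HE$ and to the vertical bundle $T^vE$ gives
\begin{equation}\label{split}
T^*E\cong f^*T^*B\oplus(T^vE)^* .
\end{equation}
Let $\nabla^f$ be the sum of $f^*\nabla^B$ and of the projection of $\nabla^E$ to the vertical bundle. It is compatible with the direct sum metric. Join $\nabla^f$ to $\nabla^E$ by a metric and a compatible connection over $[0,1]\times E$. Integrating the Thom form over $[0,1]$ defines $\widetilde U(f)$, with the sign for which
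\[
d\widetilde U(f)=U(\nabla^E)-U(\nabla^f).
\]

\begin{lemma}\label{cs}
The number $\int_{N(E)}\theta(V)\wedge\widetilde U(f)$ does not depend on these choices. For every smooth function $\psi$ on $E$,
\[
\int_{N(E)}d\psi\wedge\widetilde U(f)=\int_B\Big(\int_{F_b}\psi\,d\mu_{F_b}\Big)d\mu_B-\int_E\psi\,d\mu_E .
\]
\end{lemma}

\begin{proof}
Since $\theta(V)$ is closed, Stokes' theorem shows that the number does not depend on the interpolation.

In a local trivialization $N(E)=N(B)\times N(F)$. The fiber component of a horizontal vector is tangent to the stratum of $F$ at that point, and covectors in $N(F)$ annihilate such vectors. So the restriction of \eqref{split} to $N(E)$ is the product splitting, whatever $T^HE$ is. Hence the transgression form along a path of horizontal distributions vanishes on $N(E)$. This proves the first claim.

On $N(E)$ the form $U(\nabla^f)$ is the product of the two Thom forms, and $U(\nabla^B)$ has top degree on $N(B)$. By \eqref{MQ}, $\int_{N(E)}\psi\,U(\nabla^f)$ is the iterated integral in the statement. Now apply Stokes' theorem to $\psi\,\widetilde U(f)$.
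\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For a flat bundle of rank $r$ over $M$ put $\hat\rho=\rho_\an-rA(M)$ and $\|\cdot\|=e^{-\hat\rho}|\cdot|$. Since $A$ is local and does not involve $h$, this norm satisfies Proposition \ref{exc} and the variation formula of Theorem \ref{localGB}. For unimodular $h$ it is the Milnor norm, by Theorem \ref{CM}.

Choose $0\ne e\in\det H^*(B;H^*(F;V))$. The alternating sum of the ranks of the bundles $H^q(F;V)$ is $r\chi(F)$. So the right side of the theorem minus its left side is
\[
\Xi=\ln\|\lambda_fe\|_E-\ln\|e\|_B+\int_B\hat\rho(F_b;V)\,d\mu_B+\int_{N(E)}\theta(V)\wedge\widetilde U(f).
\]
We show $\Xi=0$ in four steps.

\emph{Step 1: $\Xi$ does not depend on $h$.} Change $h$ so that the norm on $\det V$ is multiplied by $e^\psi$. Let the harmonic norm on $\det H^*(F_b;V)$ be multiplied by $e^{\nu(b)}$. We apply Theorem \ref{localGB} to $E$, to $B$ and to the fibers. The first term changes by $\int_E\psi\,d\mu_E$ and the second by $-\int_B\nu\,d\mu_B$. The third changes by $\int_B(\nu(b)-\int_{F_b}\psi\,d\mu_{F_b})\,d\mu_B$. The form $\theta(V)$ changes by $d\psi$. By Lemma \ref{cs} the four changes add up to zero.

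\emph{Step 2: reduction to trivial fiber bundles.} We claim that $B'\mapsto\Xi(f^{-1}B'\to B')$ is excisive on domains $B'\subset B$. The last two terms of $\Xi$ are local integrals, so only the first two matter.

Let $(B_i,X_i)$ be an excision pair with common part $(Z,Y)$. Triangulate $B_i$ with $X_i$ and $Z$ as subcomplexes. Compatibly with the preimages of subcomplexes, $f^{-1}B_i$ is homotopy equivalent to a finite CW-complex whose cells are products of cells of $B_i$ and $F$ \cite[Section 1]{LST}. Filter its cochain complex by the skeleta of $B_i$. The short exact sequence of the pair $(f^{-1}B_i,f^{-1}X_i)$ stays short exact on the pages $E_0$ and $E_1$ of the spectral sequence.

By \cite[Theorem 4.4]{LST}, the torsion isomorphism $\det C^*\to\det H^*(C^*)$ of a finite filtered complex is, up to sign, the composite of those of the pages. Here it is thus the composite of those of $E_0$ and $E_1$ with $\lambda_f$. Torsion isomorphisms are multiplicative in short exact sequences \cite[Theorem 3.2]{Mi}. Apply this to the total complex, to $E_0$ and to $E_1$. It follows that, under \eqref{les}, the map $\lambda_f$ over $B_i$ is the tensor product of $\lambda_f$ over $X_i$ and the relative $\lambda_f$ over $(Z,Y)$. The last map does not depend on $i$. Proposition \ref{exc}, applied both in $E$ and in $B$, now proves the claim.

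Cover $B$ by contractible open sets over which $f$ is trivial. By Lemma \ref{frag} we may assume that $E=B\times F$ and that $V$ is pulled back from $F$. The metric on $E$ is still arbitrary. By Lemma \ref{cs} we may use the product horizontal distribution.

\emph{Step 3: reduction to trivial flat bundles.} Let $F'\subset F$ be a domain. Choose nonzero elements $\mathfrak b\in\det H^*(B;\rr)$ and $\mathfrak f\in\det H^*(F';V)$. For the bundle $B\times F'\to B$ take $e=\mathfrak b^{r\chi(F')}\otimes\mathfrak f^{\chi(B)}$. The flat bundles $H^q(F';V)$ are trivial. Comparing their metrics with constant ones by Theorem \ref{localGB} gives
\[
\ln\|e\|_B=r\chi(F')\ln\|\mathfrak b\|_B+\int_B\ln|\mathfrak f|_{F'_b}\,d\mu_B .
\]
Therefore
\begin{equation}\label{kunneth}
\Xi=\ln\|\lambda_fe\|_{B\times F'}-r\chi(F')\ln\|\mathfrak b\|_B-\int_B\ln\|\mathfrak f\|_{F'_b}\,d\mu_B+\int_{N(B\times F')}\theta(V)\wedge\widetilde U(f).
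\end{equation}
Here $\lambda_f$ is the K\"unneth isomorphism. For a cut of $F'$, the long exact sequence of $(B\times F',B\times X)$ is that of $(F',X)$ tensored with $H^*(B;\rr)$. Apply Proposition \ref{exc} to $B\times F'$ and to each fiber $F'_b$, and use that $\chi$ and the last integral are excisive. This shows that \eqref{kunneth} is excisive as a function of $F'$. By Lemma \ref{frag} we may assume that $V$ is trivial.

\emph{Step 4: the trivial case.} By Step 1 we may take $h$ constant. Then $\theta(V)=0$, and all norms in \eqref{kunneth} are Milnor norms. In particular $\|\mathfrak f\|_{F'_b}$ does not depend on $b$. Since $\mu_B(B)=\chi(B)$, the equation $\Xi=0$ is the product formula for Milnor torsion.
\end{proof}

\begin{proof}[Proof of the corollaries]
The first claim of Corollary \ref{straight} is \eqref{str}. The second follows because
\[
\chi(\partial^1E)=\chi(B)\chi(\partial^1F)+\chi(F)\chi(\partial^1B),
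\]
so that $A(f)=0$.

In Corollary \ref{acyclic} the second, third and fourth terms on the right side of Theorem \ref{main} vanish, and $r\chi(F)=0$. By Theorem \ref{CM}, $\rho_\an(F_b;V)-rA(F_b)$ is the Milnor torsion of the acyclic fiber. This does not depend on $b$, and $\mu_B(B)=\chi(B)$.

Corollary \ref{anomaly} is the case of Theorem \ref{main} in which $F$ is a point.
\end{proof}

\end{document}
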